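\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title[Non-uniqueness for the thin-film and DLSS equations]
{Sharp non-uniqueness of finite energy solutions to the thin-film and
Derrida--Lebowitz--Speer--Spohn equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Wasserstein gradient flows of the energies
$\frac1{2\alpha}\int|\nabla\rho^\alpha|^2$ on the $d$-dimensional torus. They include the
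thin-film equation with linear mobility ($\alpha=1$) and the
Derrida--Lebowitz--Speer--Spohn equation ($\alpha=1/2$). For $d\ge2$ and $\alpha>1/2-1/d$,
we show that every smooth positive datum, even a constant one, has infinitely many bounded
weak solutions that are continuous in the energy space. In contrast, a H\"older continuous
weak solution agrees with the classical one. Hence the restriction $d\ge 2$ is necessary,
and for $d=2$ the Sobolev exponent $1$ is optimal. For a dense set of data, non-uniqueness
persists under the energy-dissipation inequality. The solutions are built by convex
integration, with a scalar stress of one sign and radial wells of critical capacity.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background and main results}
On the torus $\T=\mathbb R^d/\mathbb Z^d$, consider the fourth order equation
\begin{equation}\label{eq}
\partial_t\rho+\dv\big(\rho\,\nabla(\rho^{\alpha-1}\Delta\rho^\alpha)\big)=0
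\end{equation}
for a density $\rho\ge0$, where $\alpha>0$. Formally, it is the Wasserstein gradient flow of
\begin{equation}\label{energy}
E(\rho)=\frac1{2\alpha}\int_{\T}|\nabla u|^2\,dx,\qquad u:=\rho^\alpha .
\end{equation}
For $\alpha=1$ it is the thin-film equation $\partial_t\rho+\dv(\rho\nabla\Delta\rho)=0$.
For $\alpha=1/2$ it is the Derrida--Lebowitz--Speer--Spohn (DLSS) equation \cite{DLSS},
which also appears in quantum semiconductor models, and $E$ is a multiple of the Fisher
information. Global nonnegative weak solutions were constructed in \cite{BF,DGG} for thin
films, in \cite{GST,JM} for the DLSS equation, and by Matthes--McCann--Savar\'e \cite{MMS}
for all $\alpha\in[1/2,1]$.

For smooth positive $\rho$, equation \eqref{eq} reads $\partial_t\rho+\N(u)=0$, where
\begin{align}
\N(u)&=\Delta(u\Delta u)-\frac1\alpha\dv(\Delta u\,\nabla u)\label{N1}\\
&=\frac12\Delta^2(u^2)-\Big(1-\frac1{2\alpha}\Big)\Delta|\nabla u|^2
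-\frac1\alpha\dv\dv(\nabla u\otimes\nabla u).\label{N2}
\end{align}
The expression \eqref{N2} is a distribution as soon as $u\in H^1$. It is singled out in
\cite[Remark 1.1]{MMS} as the natural variational formulation of the gradient flow, being
the one that the minimizing movement scheme produces.

Uniqueness is less well understood than existence. For the one-dimensional DLSS equation,
Bleher--Lebowitz--Speer \cite{BLS} proved uniqueness of positive solutions in $C_tH^1_x$.
In higher dimensions, Fischer \cite{F} proved uniqueness in a class with second order
Sobolev regularity, which contains the solutions of \cite{JM}. Recently,
Matthes--Savar\'e--Schlichting \cite{MSS} showed that the DLSS operator generates a
canonical contraction semigroup for $\sqrt\rho$ in $L^2$. See \cite{TC} for a uniqueness
class for one-dimensional thin films, and \cite{HHL} for weak--strong uniqueness of
energy-dissipating solutions to related flows of Cahn--Hilliard type. In the opposite
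direction, there are examples of non-uniqueness by Beretta--Bertsch--Dal Passo \cite{BBD}
for thin films and by J\"ungel--Matthes \cite{JM} for the DLSS equation. Both rely on a
datum that already vanishes somewhere. As far as we know, it has remained undecided for
$d\ge2$ whether the finite energy formulation \eqref{N2} determines the evolution of a
smooth positive datum, or even that of a flat film.

In fluid dynamics, questions of this kind have been answered by convex integration,
starting with De Lellis--Sz\'ekelyhidi \cite{DS1,DS2} for the Euler equations.
Buckmaster--Vicol \cite{BV} used concentrated building blocks to prove non-uniqueness of
finite energy solutions to the Navier--Stokes equations, and Buckmaster--Colombo--Vicol
\cite{BCV} joined two arbitrary strong solutions by a weak one. For fluids with energies
like \eqref{energy}, Donatelli--Feireisl--Marcati \cite{DFM} constructed wild solutions by
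making the solenoidal part of the momentum oscillate. Equation \eqref{eq} has no such free
variable.

We work with the following solutions. Throughout, $u$ denotes $\rho^\alpha$, and likewise
for $\bar u$, $u'$ and $u_q$.

\begin{Definition}[Weak solution]\label{def}
Let $I$ be an interval. A bounded function $\rho\ge0$ on $I\times\T$ is a \emph{weak
solution} of \eqref{eq} if $u\in C(I;H^1(\T))$ and $\partial_t\rho+\N(u)=0$ in the sense of
distributions, with $\N$ given by \eqref{N2}.
\end{Definition}

Such a $\rho$ belongs to $C(I;L^p)$ for every $p<\infty$ and conserves mass. Write
$\Delta^{-1}f$ for the solution of $\Delta v=f-\int f$ with zero mean, and set
\[
\theta=2\alpha-1+\frac2d .
\]
When $\theta>0$, we define the \emph{defect} of a smooth positive function $\bar\rho(t,x)$
with constant mass by
\[
\D(t)=\frac1\theta\max_{x\in\T}
\Big[-\Delta^{-1}\big(\partial_t\bar\rho+\N(\bar u)\big)(t,x)\Big]\ge0 .
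\]
It is continuous, and it vanishes exactly at the times when $\bar\rho$ satisfies \eqref{eq}.

\begin{Theorem}[Main result]\label{main}
Let $d\ge2$ and $\alpha>1/2-1/d$. Let $I$ be a compact interval, and let
$\bar\rho\in C^\infty(I\times\T)$ be positive with constant mass. Suppose that $e\in C(I)$
satisfies $e\ge E(\bar\rho)+\D$, with strict inequality wherever $\D>0$, and put
\[
O=\{t\in I:\ e(t)>E(\bar\rho(t))+\D(t)\}.
\]
For every $\varepsilon>0$ and $1\le p<\infty$ there is a weak solution $\rho$ on $I$ with
the following properties.
\begin{enumerate}
\item[(i)] $E(\rho(t))=e(t)$ for all $t\in I$, and $\rho(t)=\bar\rho(t)$ for $t\notin O$.
\item[(ii)] Both $\rho$ and $1/\rho$ belong to $C^1(I;L^s)$ for all $s<\infty$, and
\[
\|\rho-\bar\rho\|_{C^1(I;L^p)}+\|1/\rho-1/\bar\rho\|_{C^1(I;L^p)}\le\varepsilon .
\]
\item[(iii)] For $t\in O$, the essential infimum of $\rho(t)$ over every ball is zero.
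\item[(iv)] If $O=I$, and $\bar\rho$ and $e$ are independent of $t$ on each of finitely many
disjoint closed intervals of positive length, then so is $\rho$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}[Non-uniqueness for smooth data]\label{cor}
Let $d\ge2$ and $\alpha>1/2-1/d$.
\begin{enumerate}
\item[(a)] Any two smooth positive densities of equal mass are joined, in any time $T>0$,
by infinitely many weak solutions. Every smooth positive datum has infinitely many weak
solutions on $[0,\infty)$.
\item[(b)] Let $\bar\rho$ be a smooth positive solution on $[0,T]$. Every continuous
$e\ge E(\bar\rho)$ with $e(0)=E(\bar\rho(0))$ is the energy of a weak solution with datum
$\bar\rho(0)$.
\end{enumerate}
\end{Corollary}

Thus a flat film can start to move with any continuous nonnegative energy profile that
vanishes at $t=0$. If $\bar\rho(0)$ is not constant, the profiles
$(1-\lambda)E(\bar\rho(t))+\lambda E(\bar\rho(0))$, $0\le\lambda\le1$, are distinct and
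nonincreasing. So monotonicity of the energy does not restore uniqueness.

A stronger requirement is the energy-dissipation inequality. We call a weak solution
\emph{dissipative} if there is a locally integrable vector field $J$ such that
$\partial_t\rho+\dv J=0$ and
\begin{equation}\label{EDI}
E(\rho(t_2))+\int_{t_1}^{t_2}\!\!\int_{\T}\frac{|J|^2}{\rho}\,dx\,dt\le E(\rho(t_1))
\qquad\text{for all }t_1\le t_2 .
\end{equation}
The inner integral bounds the squared Wasserstein speed of $\rho$. Smooth positive solutions
satisfy \eqref{EDI} with equality for $J=\rho\nabla(\rho^{\alpha-1}\Delta\rho^\alpha)$. The
next result is an analogue of the density of wild data for the Euler equations
\cite{DS2,SW}.

\begin{Theorem}[Dissipative solutions]\label{diss}
Let $d\ge2$, $\alpha>1/2-1/d$ and $1\le p<\infty$. There is a set of bounded, almost
everywhere positive data of finite energy, dense among the nonnegative functions in
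$L^p(\T)$, each of which is a stationary weak solution and also the datum of infinitely many
dissipative weak solutions on $[0,\infty)$.
\end{Theorem}

Any amount of H\"older regularity rules out Corollary \ref{cor}.

\begin{Theorem}[Weak--strong uniqueness]\label{uniq}
Let $d\ge1$ and $\alpha>0$, and let $\bar\rho$ be a smooth positive solution on $[0,T]$. If
$\rho$ is a weak solution with $\rho(0)=\bar\rho(0)$ and $u\in L^\infty(0,T;C^\gamma(\T))$
for some $\gamma>0$, then $\rho=\bar\rho$.
\end{Theorem}

\begin{Remark}[Sharpness]
In every dimension $d\ge 2$, the bound $u\in L^\infty$ in Corollary \ref{cor}(b) cannot be
improved to $u\in L^\infty_tC^\gamma_x$. For $d=2$, the space $H^1$ cannot be replaced by
$H^s$ with $s>1$ or by $W^{1,p}$ with $p>2$, as these embed in H\"older spaces. For $d=1$,
every weak solution is H\"older continuous, so the corollary is false.
\end{Remark}

\begin{Remark}[Scope]
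By (ii) and (iii), for $t\in O$ the function $u(t)$ is not continuous on any open set. In
particular $u(t)\notin H^2$ when $d\le3$. Our results concern the energy class, and they do
not decide uniqueness for $\alpha>1/2$ in the smaller class $u\in L^2_tH^2_x$. The exponent
$1/2-1/d$ is the one proposed in \cite{MMS} as the natural lower limit for the family
\eqref{eq}.
\end{Remark}

\subsection{New ingredients of the proof}
We relax \eqref{eq} to $\partial_t\rho+\N(u)=\Delta R$, where the stress $R$ is a
\emph{nonnegative scalar}. To reduce $R$, we dig a radial well of depth about $u/2$ in each
cell of a fine grid. The wells have the critical size of Cioranescu--Murat \cite{CM}: they
disappear in $L^p$ as the grid is refined, while their Dirichlet energy stays comparable to
$\int R$.

The new stress is not small. Instead, part of $R$ is moved to the bottoms of the wells, where
the equation is closer to degeneracy. A Pohozaev identity shows that a fixed fraction of
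$\int R$ is lost in this transfer when $\theta>0$, and that suffices for the iteration. The
device of gaining a fixed fraction through concentrated bumps is familiar from Wolff's
construction \cite{W}.

Wells can only absorb a stress of one sign, so $R$ must stay nonnegative at every point.
This is the main difficulty, because the interaction of a well with the background is large
near its center and changes sign. We choose the profile so that its Laplacian exceeds its
gradient by a large factor there. The positive main term then dominates the interaction
pointwise.

\section{Outline of the proof}\label{sec2}
In Sections \ref{sec2}--\ref{sec4} we assume $d\ge2$ and $\theta>0$.

\subsection{Inductive estimates and main proposition}
Fix $I,\bar\rho,e,O$ as in Theorem \ref{main}, and let $M$ be the mass of $\bar\rho$. If $O$
is empty we can take $\rho=\bar\rho$, so assume that it is not. For a smooth positive $\rho$
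on $I\times\T$ with mass $M$ at all times, define its stress by
\begin{equation}\label{R}
R=\Delta^{-1}\big(\partial_t\rho+\N(u)\big)+\theta\big(e(t)-E(\rho(t))\big).
\end{equation}
Then $R-\theta e$ is smooth, and
\begin{equation}\label{relaxed}
\partial_t\rho+\N(u)=\Delta R,\qquad \int_{\T}R\,dx=\theta\big(e-E(\rho)\big).
\end{equation}
We call $\rho$ a \emph{subsolution} if $R>0$ on $O\times\T$ and $R=0$ on
$(I\setminus O)\times\T$. Its error is measured by
\[
\delta(\rho)=\max_{t\in I}\int_{\T}R\,dx=\|R\|_{C(I;L^1)}>0 .
\]
The assumption on $e$ says that $\bar\rho$ is a subsolution.

\begin{Proposition}[Iteration]\label{iter}
There are $c_0\in(0,1)$ and $C_0>0$, depending only on $d$ and $\alpha$, with the following
property. Given a subsolution $\rho$, a compact set $K\subset O$, $\varepsilon>0$ and
$2\le p<\infty$, there is a subsolution $\rho'$, equal to $\rho$ for $t\notin O$, such that
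\begin{gather}
\delta(\rho')\le(1-c_0)\,\delta(\rho),\label{P1}\\
\|\nabla(u'-u)\|_{C(I;L^2)}^2\le C_0\,\delta(\rho),\label{P2}\\
\|u'-u\|_{C(I;L^p)}+\|\rho'-\rho\|_{C^1(I;L^p)}
+\|1/\rho'-1/\rho\|_{C^1(I;L^p)}\le\varepsilon,\label{P3}\\
u'\le u+\varepsilon,\label{P4}\\
\min_{\operatorname{dist}(y,x)\le\varepsilon}u'(t,y)\le\tfrac23\,u(t,x)
\qquad\text{for all }(t,x)\in K\times\T.\label{P5}
\end{gather}
If $O=I$, and $\rho$ and $e$ are independent of $t$ on intervals as in
Theorem \ref{main}{\rm(iv)}, then so is $\rho'$.
\end{Proposition}

The function $\rho'$ is constructed in Section \ref{sec3}, and its stress is estimated in
Section \ref{sec4}. Theorem \ref{uniq} is proved in Appendix \ref{app}.

\subsection{Proof of Theorem \ref{main}}
We may assume $p\ge2$. Choose increasing compact sets $K_q$ with union $O$, and put
$\varepsilon_q=2^{-q-1}\varepsilon$. Starting from $\rho_0=\bar\rho$, let $\rho_{q+1}$ be
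given by Proposition \ref{iter} for $\rho_q$, $K_q$, $\varepsilon_q$ and the exponent $p+q$.

By \eqref{P1}, $\delta(\rho_q)\le(1-c_0)^q\delta(\bar\rho)$. Hence \eqref{P2} and \eqref{P3}
show that $u_q$ converges in $C(I;H^1)$ to some $u$. By \eqref{P4},
$0\le u\le\max\bar u+\varepsilon$. By \eqref{P3}, $\rho_q$ and $1/\rho_q$ converge in
$C^1(I;L^s)$ for every $s<\infty$. Their limits are $\rho=u^{1/\alpha}$ and $1/\rho$, and
(ii) follows.

Convergence in $C(I;H^1)$ allows us to pass to the limit in \eqref{N2}, and the stresses
tend to zero in $C(I;L^1)$. So \eqref{relaxed} shows that $\rho$ is a weak solution with
$E(\rho)=e$. The rest of (i), and (iv), hold at every step.

For (iii), fix $t\in O$ and a ball $B$ with center $x$. Take $q$ so large that $t\in K_q$
and $\sum_{k\ge q}\varepsilon_k$ is less than the radius of $B$. Applying \eqref{P5} $n$
times gives $y_n\in B$ with $u_{q+n}(t,y_n)\le(2/3)^nu_q(t,x)$. The function $u_{q+n}(t)$ is
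continuous, and $u(t)\le u_{q+n}(t)+\sum_{k\ge q+n}\varepsilon_k$ almost everywhere. Letting
$n\to\infty$ gives (iii). \qed

\subsection{Proofs of Corollary \ref{cor} and Theorem \ref{diss}}
\begin{proof}[Proof of Corollary \ref{cor}]
Part (b) is Theorem \ref{main} with $\D=0$. For (a), let $\rho_-$ and $\rho_+$ be the two
densities. The functions $f_\pm=-\N(\rho_\pm^\alpha)-(\rho_+-\rho_-)/T$ have zero mean. Take
$\zeta\in C_c^\infty([0,1))$ with $\zeta(0)=1$, and set
\[
\bar\rho=\Big(1-\frac tT\Big)\rho_-+\frac tT\rho_+
+t\,\zeta\Big(\frac t\tau\Big)f_-+(t-T)\,\zeta\Big(\frac{T-t}\tau\Big)f_+ .
\]
For small $\tau>0$ this is positive, has constant mass, and satisfies $\D(0)=\D(T)=0$. For
each $\lambda>0$, Theorem \ref{main} with $e=E(\bar\rho)+\D+\lambda t(T-t)$ gives a weak
solution from $\rho_-$ to $\rho_+$. These solutions have different energies. To obtain
global solutions, take $\rho_+$ constant and put $\rho=\rho_+$ for $t\ge T$.
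\end{proof}

\begin{proof}[Proof of Theorem \ref{diss}]
We may assume $p\ge4$. Let $\rho_*$ be smooth and positive, and let $0<\varepsilon\le1$. It
suffices to find a datum with the stated properties within distance $\varepsilon$ of
$\rho_*$. Let $A$ be the norm of $\nabla\Delta^{-1}$ on $L^4$, and put
$\Lambda=A^2(\|1/\rho_*\|_{L^2}+1)$. Apply Theorem \ref{main} on $I=[-1,2]$ with
\[
\bar\rho(t)\equiv\rho_*,\qquad e(t)=e_0-\Lambda\min\{\max\{t,0\},1\},
\]
where $e_0$ is so large that $O=I$. By (iv), the solution $\rho$ is stationary on $[-1,0]$
and on $[1,2]$. It therefore extends to a weak solution on $\mathbb R$ which is stationary
for $t\le0$ and for $t\ge1$.

The field $J=-\nabla\Delta^{-1}\partial_t\rho$ satisfies $\partial_t\rho+\dv J=0$ and
vanishes for $t\notin[0,1]$. For $t\in(0,1)$, (ii) gives
\[
\int_{\T}\frac{|J|^2}\rho\,dx\le\|J\|_{L^4}^2\|1/\rho\|_{L^2}\le\Lambda=-e'(t).
\]
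So $\rho$ is dissipative. The translates $\rho(\cdot-\tau)$, $\tau\ge0$, all have the datum
$\rho(0)$, and their energy profiles on $[0,\infty)$ are distinct.
\end{proof}

\section{Convex integration step: the perturbation}\label{sec3}
\subsection{Intermittent wells}
Fix $h\in C_c^\infty([0,1))$ with $0\le h\le2$ and $h(\tau)=1+\tau$ on $[0,1/4]$. For
$\eta>0$ and $0<r\le\ell/16$, define on $\mathbb R^d$
\begin{equation}\label{W}
W(x)=-\eta\,G(\sigma(x)),\qquad\sigma(x)=\sqrt{|x|^2+r^2},\qquad
G(s)=\int_s^\infty\tau^{1-d}h(\tau/\ell)\,d\tau .
\end{equation}
The function $W$ is smooth, radial, nonpositive, and compactly supported in the open ball
$B_\ell$ of radius $\ell$. Its minimum is $W(0)=-a$, where $a=\eta G(r)$.

\begin{Lemma}\label{well}
There is $C_1\ge1$, depending only on $d$, such that the following hold.
\begin{enumerate}
\item[(a)] $|\nabla W|+\ell^{-1}|W|\le C_1\eta\,\sigma^{1-d}$.
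\item[(b)] $\Delta W\ge\eta\,\ell^{-1}\sigma^{1-d}$ where $\sigma\le\ell/4$, and
$|\Delta W|\le C_1\eta\,\ell^{-d}$ where $\sigma\ge\ell/4$.
\item[(c)] $C_1^{-1}\eta a\le\int|\nabla W|^2\,dx\le C_1\eta a$.
\item[(d)] There is a function $\Psi$, supported in $B_\ell$, with
\[
\Delta W\,\nabla W=-\nabla\Psi,\qquad\Psi\ge-C_1\eta^2\ell^{2-2d},\qquad
\int\Psi\,dx=\frac{d-2}{2d}\int|\nabla W|^2\,dx .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
With $h$ and $h'$ evaluated at $\sigma/\ell$, we compute
\[
\nabla W=\eta\,\sigma^{-d}h\,x,\qquad
\Delta W=\eta\big(d\,r^2\sigma^{-d-2}h+\ell^{-1}|x|^2\sigma^{-d-1}h'\big).
\]
Together with $G(s)\le2\ell s^{1-d}$, this gives (a) and the second part of (b). Where
$\sigma\le\ell/4$ we have $h\ge1$, $h'=1$ and $\sigma^{-1}\ge\ell^{-1}$. Hence
\[
\Delta W\ge\eta\,\ell^{-1}(r^2+|x|^2)\sigma^{-d-1}=\eta\,\ell^{-1}\sigma^{1-d}.
\]

For (c), put $s=|x|$. Since $s\,ds=\sigma\,d\sigma$,
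\[
\int|\nabla W|^2\,dx=|\mathbb S^{d-1}|\,\eta^2
\int_r^\infty\Big(\frac s\sigma\Big)^d\sigma^{1-d}h^2\,d\sigma .
\]
The last integral is at most $2G(r)$ and at least
$(3/4)^{d/2}\int_{2r}^{\ell/4}\sigma^{1-d}d\sigma$. By scaling, the integrals of
$\sigma^{1-d}$ over $[r,2r]$ and $[\ell/4,\ell]$ are bounded by constant multiples of those
over $[2r,4r]$ and $[\ell/8,\ell/4]$. The latter two intervals lie in $[2r,\ell/4]$. Thus
$G(r)\le C\int_{2r}^{\ell/4}\sigma^{1-d}d\sigma$, which proves (c).

For (d), set $\Psi(x)=\int_{|x|}^\infty(\Delta W\,\partial_sW)(s)\,ds$. Then
$\nabla\Psi=-\Delta W\,\nabla W$. The integrand is nonnegative where $\sigma\le\ell/4$.
Elsewhere its absolute value is at most $C\eta^2\ell^{1-2d}$, and it vanishes for
$s\ge\ell$. This gives the lower bound, after enlarging $C_1$. Finally, integration by parts
yields
\[
d\int\Psi\,dx=-\int x\cdot\nabla\Psi\,dx=\int\Delta W\,(x\cdot\nabla W)\,dx
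=\frac{d-2}2\int|\nabla W|^2\,dx .\qedhere
\]
\end{proof}

\subsection{The perturbation}
Let $\rho,K,\varepsilon,p$ be as in Proposition \ref{iter}, and write $\delta=\delta(\rho)$.
The set $\{t:\int R\,dx\ge\delta/2\}$ is a compact subset of $O$. Enlarging $K$, we may
assume that
\begin{equation}\label{K}
\int_{\T}R\,dx<\delta/2\qquad\text{for }t\notin K .
\end{equation}
Choose a finite union $K'\subset O$ of compact intervals, and $\chi\in C^\infty(I;[0,1])$
with $\chi=1$ on $K$, such that $\operatorname{supp}\chi$ lies in the interior of $K'$
relative to $I$. If $O=I$, take $K'=I$ and $\chi\equiv1$.

On $K'\times\T$ the stress has a positive minimum $R_{\min}$. Pick a smooth function
$\tilde e$ with $\theta|e-\tilde e|\le R_{\min}/3$, and set
$m=\frac34(R-\theta e+\theta\tilde e)$. Then $m$ is smooth and
\begin{equation}\label{m}
R/2\le m\le R\qquad\text{on }K'\times\T .
\end{equation}
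In the situation of the last sentence of Proposition \ref{iter}, we choose $\tilde e$
constant on each of the given intervals.

The only remaining parameter is the scale $\ell$, with $1/(2\ell)\in\mathbb N$. It will be
taken small in terms of all the objects fixed so far. We write $X\lesssim Y$ if $X\le CY$,
where $C$ may depend on those objects but not on $\ell$, $t$, $x$ or the index $j$ below.
Unless stated otherwise, $t\in K'$.

Divide $\T$ into cubes $Q_j$ of side $2\ell$ and center $x_j$, and let
$B_j=B(x_j,\ell)\subset Q_j$. For small $\ell$,
\begin{equation}\label{osc}
\frac9{10}\le\frac{u(t,x)}{u(t,x_j)}\le\frac{11}{10},\qquad
\frac9{10}\le\frac{R(t,x)}{R(t,x_j)}\le\frac{11}{10}\qquad\text{for }x\in Q_j .
\end{equation}
Define $\eta_j(t)$ and $r_j(t)\in(0,\ell/16)$ by
\begin{equation}\label{par}
\eta_j=\frac{\ell^d}{8C_1}\,\frac{m(t,x_j)}{u(t,x_j)},\qquad
\eta_j\,G(r_j)=\frac12\,u(t,x_j).
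\end{equation}
Note that $\ell^d\lesssim\eta_j\lesssim\ell^d$ and $|\dot\eta_j|\lesssim\eta_j$. We have
$\eta_jG(\ell/16)\lesssim\ell^2$ and $G'<0$ on $(0,\ell/4]$. Moreover $G(0+)=\infty$,
because $d\ge2$. So for small $\ell$ the radius $r_j$ exists, is unique, and is smooth in
$t$.

Let $W_j,\sigma_j,\Psi_j$ be the functions of \eqref{W} and Lemma \ref{well} with parameters
$\eta_j,r_j$, centered at $x_j$. The principal part of the perturbation is
\[
w=\chi(t)\sum_jW_j ,
\]
extended by zero for $t\notin K'$. The summands have disjoint supports. By \eqref{osc} and
\eqref{par},
\begin{equation}\label{low}
\tfrac49u\le u+w\le u .
\end{equation}
To restore the mass, we add a corrector $c(t)\ge0$ and define
\begin{equation}\label{u'}
u'=u+w+c(t),\qquad\rho'=(u')^{1/\alpha},\qquad\text{where}\quad
\int_{\T}(u+w+c)^{1/\alpha}\,dx=M .
\end{equation}
The existence of $c$ is checked in Lemma \ref{mass}.

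\subsection{Estimates of the perturbation}
The errors will be compared with the weight
\[
g=\ell^d\sigma_j^{1-d}\ \text{ on }B_j,\qquad g=0\ \text{ outside }\textstyle\bigcup_jB_j .
\]

\begin{Lemma}\label{size}
We have
\begin{gather}
|\nabla w|+\ell^{-1}|w|\lesssim\chi g,\qquad
|w|+|\partial_tw|\lesssim\min\{1,\ell g\},\label{pt}\\
\|g\|_{L^1}\lesssim\ell,\qquad
\int_{\T}\frac{g(t,y)}{\operatorname{dist}(x,y)^{d-1}}\,dy
\lesssim\ell\,\big(1+g(t,x)\big).\label{g}
\end{gather}
Moreover, with $C_2\ge1$ depending only on $d$,
\begin{equation}\label{en}
C_2^{-1}\chi^2\int_{\T}R\,dx\le\int_{\T}|\nabla w|^2\,dx\le C_2\,\chi^2\int_{\T}R\,dx .
\end{equation}
\end{Lemma}

\begin{proof}
The first bound in \eqref{pt} is Lemma \ref{well}(a). Together with \eqref{par}, that lemma
also gives $|W_j|\lesssim\min\{1,\ell g\}$. Differentiating the second relation in
\eqref{par}, we find
\[
\eta_jr_j^{1-d}h(r_j/\ell)\,\dot r_j=\dot\eta_jG(r_j)-\tfrac12\partial_tu(t,x_j).
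\]
The right side is bounded and $h(r_j/\ell)\ge1$, so $\eta_jr_j^{1-d}|\dot r_j|\lesssim1$.
Hence on $B_j$
\[
|\partial_tW_j|\le\frac{|\dot\eta_j|}{\eta_j}|W_j|+2\eta_j\sigma_j^{-d}r_j|\dot r_j|
\lesssim|W_j|+\Big(\frac{r_j}{\sigma_j}\Big)^{d}.
\]
From $1\lesssim\eta_jG(r_j)\le2\eta_j\ell r_j^{1-d}$ we get $r_j^{d-1}\lesssim\ell^{d+1}$.
Therefore $(r_j/\sigma_j)^d\le(r_j/\sigma_j)^{d-1}\lesssim\min\{1,\ell g\}$, and \eqref{pt}
follows.

We have $\int_{B_j}g\lesssim\ell^{d+1}$, and there are $(2\ell)^{-d}$ balls. This gives
$\|g\|_{L^1}\lesssim\ell$. In the second integral in \eqref{g}, the balls with
$\operatorname{dist}(x,x_j)\ge2\ell$ contribute at most a constant times
\[
\ell\sum_{\operatorname{dist}(x,x_j)\ge2\ell}\ell^d\operatorname{dist}(x,x_j)^{1-d}
\lesssim\ell .
\]
The number of remaining balls is bounded. Split each of them according to whether
$\sigma_j(y)\ge\sigma_j(x)/2$. On the first part, use
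$g(y)\lesssim\ell^d\sigma_j(x)^{1-d}$ and $\int_{B_j}|x-y|^{1-d}dy\lesssim\ell$. On the
second part $|x-y|\ge\sigma_j(x)/2$, because $\sigma_j$ is $1$-Lipschitz. Both parts
therefore contribute $\lesssim\ell^{d+1}\sigma_j(x)^{1-d}$. This quantity equals $\ell g(x)$
if $x\in B_j$, and it is at most $\ell^2$ otherwise. This proves \eqref{g}.

By Lemma \ref{well}(c) and \eqref{par}, $\int|\nabla W_j|^2$ is comparable to
$\ell^dm(t,x_j)$. By \eqref{m} and \eqref{osc}, this is comparable to $\int_{Q_j}R$. The
constants in both comparisons depend only on $d$. Summing over $j$ gives \eqref{en}.
\end{proof}

\begin{Lemma}\label{mass}
For small $\ell$, \eqref{u'} determines a smooth function $c\ge0$ on $I$. It vanishes where
$\chi$ does, and $c+|\dot c|\lesssim\ell^2$. For $\beta\in\{1,1/\alpha,-1/\alpha\}$ and each
fixed $s\in[1,\infty)$,
\begin{equation}\label{Lp}
\|(u')^\beta-u^\beta\|_{C^1(I;L^s)}\lesssim\ell^{2/s}.
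\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{pt} and \eqref{g},
\begin{equation}\label{wLp}
\|w\|_{L^s}+\|\partial_tw\|_{L^s}\lesssim\ell^{2/s}.
\end{equation}
Consider the integral in \eqref{u'} as a function of $c\in[0,1]$. By \eqref{low} and
\eqref{wLp}, its value at $c=0$ lies in $[M-C\ell^2,M]$. By \eqref{low}, its derivative is
bounded below by a positive constant independent of $\ell$. Hence there is a unique solution
$c$, and $c\lesssim\ell^2$. It is zero when $w=0$, and it is smooth by the implicit function
theorem.

Differentiate \eqref{u'} in time and use $\int u^{1/\alpha-1}\partial_tu=0$. This gives
\[
\dot c\int(u')^{1/\alpha-1}
=-\int\big((u')^{1/\alpha-1}-u^{1/\alpha-1}\big)\partial_tu
-\int(u')^{1/\alpha-1}\partial_tw ,
\]
so $|\dot c|\lesssim\ell^2$. Since $u$ and $u'$ stay in a compact subset of $(0,\infty)$
independent of $\ell$,
\[
|(u')^\beta-u^\beta|+|\partial_t((u')^\beta-u^\beta)|\lesssim|w|+|\partial_tw|+\ell^2 .
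\]
Now \eqref{Lp} follows from \eqref{wLp}.
\end{proof}

For small $\ell$, these lemmas give all the assertions of Proposition \ref{iter} that do not
involve the new stress. Indeed, \eqref{en} gives \eqref{P2}, \eqref{Lp} gives \eqref{P3},
and $u'\le u+c$ gives \eqref{P4}. For $t\in K$ and $x\in Q_j$, \eqref{osc} shows that
\[
u'(t,x_j)=\tfrac12u(t,x_j)+c\le\tfrac59u(t,x)+c\le\tfrac23u(t,x),
\]
which is \eqref{P5}. Clearly $\rho'=\rho$ for $t\notin\operatorname{supp}\chi$. Finally, on
an interval where $\rho$, $e$, $\tilde e$ and $\chi$ are independent of $t$, so are
$m,\eta_j,r_j,c$, and hence $\rho'$.

\section{Convex integration step: the stress}\label{sec4}
Let $R'$ be the stress \eqref{R} of $\rho'$. The following proposition completes the proof of
Proposition \ref{iter}.

\begin{Proposition}\label{stress}
For small $\ell$, the function $\rho'$ is a subsolution and satisfies \eqref{P1}.
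\end{Proposition}

\begin{proof}
For $t\notin\operatorname{supp}\chi$ we have $R'=R$, so let $t\in K'$. Put
\[
\kappa=\frac\theta{2\alpha}=1-\frac{d-2}{2\alpha d}>0,\qquad\Psi=\chi^2\sum_j\Psi_j .
\]
By Lemma \ref{well}(d) and the disjointness of the supports,
\begin{equation}\label{Psi}
\Delta w\,\nabla w=-\nabla\Psi,\qquad\Psi\ge-C\ell^2,\qquad
\frac1\alpha\int\Psi=(1-\kappa)\int|\nabla w|^2 .
\end{equation}

\emph{Step 1: decomposition.} The product rule gives
\begin{gather*}
u'\Delta u'-u\Delta u=u'\Delta w+(w+c)\Delta u,\\
\Delta u'\,\nabla u'-\Delta u\,\nabla u=-\nabla\Psi+\Delta(w\nabla u)-F,
\end{gather*}
where
\[
F=2\,\nabla^2u\,\nabla w+w\,\nabla\Delta u-\Delta u\,\nabla w .
\]
Insert these identities in \eqref{N1}, and use \eqref{relaxed} for $\rho$ and $\rho'$. We
obtain
\begin{equation}\label{dec}
R'=R+u'\Delta w+\frac1\alpha\Psi+\mathcal E+b(t),
\end{equation}
where $b$ is independent of $x$ and
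\[
\mathcal E=(w+c)\Delta u-\frac1\alpha\dv(w\nabla u)+\frac1\alpha\Delta^{-1}\dv F
+\Delta^{-1}\partial_t(\rho'-\rho).
\]

\emph{Step 2: the error terms.} By \eqref{pt} and Lemma \ref{mass}, the first two terms of
$\mathcal E$ are bounded by $C(\chi g+\ell^2)$, and $|F|\lesssim\chi g$. The kernel of
$\Delta^{-1}\dv$ on $\T$ is bounded by $C\operatorname{dist}(x,y)^{1-d}$. So \eqref{g} gives
$|\Delta^{-1}\dv F|\lesssim\chi\ell(1+g)$. The operator $\Delta^{-1}$ maps $L^d$ to
$L^\infty$, so by \eqref{Lp} the last term is bounded by $C\ell^{2/d}$. Since $d\ge2$, we
conclude that
\begin{equation}\label{err}
|\mathcal E|\lesssim\chi g+\ell^{2/d},\qquad\|\mathcal E\|_{L^1}\lesssim\ell^{2/d}.
\end{equation}

Let $X=\int\nabla u\cdot\nabla w$, so that $|X|\lesssim\|g\|_{L^1}\lesssim\ell$. The second
identity in \eqref{relaxed} gives
\begin{equation}\label{mean}
\int R'-\int R=-\theta\big(E(\rho')-E(\rho)\big)=-\kappa\int|\nabla w|^2-2\kappa X .
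\end{equation}
On the other hand, integration by parts and \eqref{Psi} give
\[
\int\Big(u'\Delta w+\frac1\alpha\Psi\Big)
=-X-\int|\nabla w|^2+(1-\kappa)\int|\nabla w|^2=-\kappa\int|\nabla w|^2-X .
\]
When we integrate \eqref{dec}, the terms of order one therefore cancel. This is the reason
for the value of $\theta$ in \eqref{R}. What remains is
\begin{equation}\label{b}
b=(1-2\kappa)X-\int\mathcal E,\qquad|b|\lesssim\ell^{2/d}.
\end{equation}

\emph{Step 3: positivity.} By \eqref{Psi}, \eqref{dec}, \eqref{err} and \eqref{b},
\begin{equation}\label{lower}
R'\ge R+u'\Delta w-C\chi g-C\ell^{2/d}.
\end{equation}
At points of $B_j$ with $\sigma_j\le\ell/4$, Lemma \ref{well}(b) and \eqref{low} give
$u'\Delta w\gtrsim\ell^{-1}\chi g$. For small $\ell$ this absorbs the term $C\chi g$ in
\eqref{lower}.

At all other points $g\lesssim\ell$. If such a point lies in $B_j$, then for small $\ell$ we
have $u'\le\frac32u(t,x_j)$ and $m(t,x_j)\le2R$ there. So Lemma \ref{well}(b) and
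\eqref{par} give
\[
|u'\Delta w|\le\tfrac32u(t,x_j)\,C_1\eta_j\ell^{-d}=\tfrac3{16}m(t,x_j)\le\tfrac12R .
\]
Outside the balls, $\Delta w=0$. In every case,
\[
R'\ge\tfrac12R_{\min}-C\ell^{2/d}>0\qquad\text{on }K'\times\T
\]
for small $\ell$. Thus $\rho'$ is a subsolution.

\emph{Step 4: decay.} Put $c_0=\frac12\min\{\kappa/C_2,1/2\}$. By \eqref{mean} and
\eqref{en},
\[
\int R'\le(1-2c_0\chi^2)\int R+C\ell ,
\]
and this also holds for $t\notin K'$. For $t\in K$ we have $\chi=1$. For $t\notin K$ we use
\eqref{K} and $2c_0\le1/2$. In both cases $\int R'\le(1-2c_0)\delta+C\ell$. Taking $\ell$
small proves \eqref{P1}.
\end{proof}

\appendix
\section{Weak--strong uniqueness}\label{app}
\begin{proof}[Proof of Theorem \ref{uniq}]
Fix $0<\gamma'<\min\{\gamma,1\}$. By interpolation, $u\in C([0,T];C^{\gamma'})$. Let $t_0$
be the largest time such that $\rho=\bar\rho$ on $[0,t_0]$, and suppose that $t_0<T$. On a
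short interval $[t_0,t_1]$, both densities take values in a compact subset of $(0,\infty)$.
There $z=\rho-\bar\rho$ is continuous with values in $H^1\cap C^{\gamma'}$, has zero mean,
and vanishes at $t_0$. Below, the constants stay fixed when $t_1$ is decreased.

Write \eqref{N2} as $\N(u)=\Delta^2P(\rho)-\dv\dv S$, where $P(\rho)=\rho^{2\alpha}/2$ and
$S$ is a quadratic expression in $\nabla\rho$ whose coefficients are smooth functions of
$\rho$. Let $\bar S$ be the same expression for $\bar\rho$. Since $\bar\rho$ is smooth, there
are $\nu,C>0$ with
\begin{gather*}
|S-\bar S|\le C\big(|\nabla z|^2+|\nabla z|+|z|\big),\\
\nabla\big(P(\rho)-P(\bar\rho)\big)\cdot\nabla z\ge\nu|\nabla z|^2-C|z||\nabla z| .
\end{gather*}
Put $\varphi=-\Delta^{-1}z$. Then $\|\nabla^2\varphi\|_{L^2}=\|z\|_{L^2}$, and the Schauder
estimate gives $\|\nabla^2\varphi\|_{C^{\gamma'}}\le C\|z\|_{C^{\gamma'}}$. Testing the
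equation for $z$ with $\varphi$ yields
\[
\frac12\frac d{dt}\|\nabla\varphi\|_{L^2}^2
+\int\nabla\big(P(\rho)-P(\bar\rho)\big)\cdot\nabla z=\int(S-\bar S):\nabla^2\varphi .
\]
To justify this, mollify the equation in $x$, test with the mollification of $\varphi$, and
integrate in time. One can pass to the limit because $S\in L^\infty_tL^1_x$,
$P(\rho)\in L^\infty_tH^1_x$, and the mollifications of $\nabla^2\varphi$ converge uniformly.
It follows that
\[
\frac12\frac d{dt}\|\nabla\varphi\|_{L^2}^2
+\big(\nu-C\|z\|_{C^{\gamma'}}\big)\|\nabla z\|_{L^2}^2
\le C\|z\|_{L^2}\|\nabla z\|_{L^2}+C\|z\|_{L^2}^2 .
\]
Decrease $t_1$ so that $C\|z\|_{C^{\gamma'}}\le\nu/2$. Using
$\|z\|_{L^2}^2\le\|\nabla\varphi\|_{L^2}\|\nabla z\|_{L^2}$ and Young's inequality, we obtain
\[
\frac d{dt}\|\nabla\varphi\|_{L^2}^2\le C\|\nabla\varphi\|_{L^2}^2 .
\]
Hence $z=0$ on $[t_0,t_1]$, which contradicts the choice of $t_0$.
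\end{proof}

\end{document}
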